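\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ls}{\lesssim_\sharp}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Non-existence of the inviscid limit]{Non-existence of the inviscid limit for the one-dimensional compressible Navier-Stokes-Fourier equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Vanishing viscosity is expected to select one solution of the compressible Euler equations. We prove that it does not, even in one space dimension, for an ideal gas, and arbitrarily close to a constant state. We construct a fixed H\"older continuous initial datum whose Navier-Stokes-Fourier solutions have a continuum of strong limit points as the viscosity and the heat conductivity tend to zero. Each of these limits is a continuous entropy solution. The datum can be taken small in $\mathsf p$-variation for any $\mathsf p>1$, and data without an inviscid limit are dense. The proof has two main ingredients: 1) a chain of unstable acoustic resonators, each of which sets the time at which the next larger one releases its energy; 2) the fact that heat conduction starts this chain at a time proportional to the logarithm of the Reynolds number, so that the viscosity can serve as a shooting parameter.
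\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main result}

In the Lagrangian mass coordinate, a viscous and heat-conducting gas on the line obeys
\begin{equation}\label{NS}
\begin{cases}
v_t-u_x=0,\\
u_t+p_x=\nu\big(\frac{\mu u_x}{v}\big)_x,\\
\big(c_v\theta+\frac{u^2}2\big)_t+(pu)_x=\nu\big(\frac{\kappa\theta_x+\mu uu_x}{v}\big)_x .
\end{cases}
\end{equation}
The unknown $U=(v,u,\theta)$ consists of the specific volume, the velocity and the temperature. The constants $\mu,\kappa>0$ are fixed, and $1/\nu$ is the Reynolds number. The gas is ideal, with pressure and entropy
\[
p=\frac\theta v,\qquad S=\log v+c_v\log\theta,\qquad c_v=\frac1{\gamma-1},\quad\gamma>1 .
\]
Setting $\nu=0$ gives the Euler system
\begin{equation}\label{E}
v_t-u_x=0,\qquad u_t+p_x=0,\qquad \big(c_v\theta+\tfrac{u^2}2\big)_t+(pu)_x=0 .
\end{equation}
By scaling and Galilean invariance, every constant state can be reduced to $U_*=(\gamma,0,\gamma)$.

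Suppose that $U_0$ is continuous and equal to a constant outside a compact set, with $v_0,\theta_0>0$. Then \eqref{NS} has a unique global weak solution $U^\nu$ with datum $U_0$, and it depends continuously on the datum \cite{JZ}. All we use about $U^\nu$ is that it is the limit in measure of the global smooth solutions \cite{Ka,KS} issued from mollifications of $U_0$. The question we study is whether $U^\nu$ converges as $\nu\to0$.

Much is known in the positive direction. For data of small total variation and artificial viscosity, convergence is the theorem of Bianchini and Bressan \cite{BB}. For the isentropic Navier-Stokes equations, Chen and Perepelitsa \cite{CP} obtained convergent subsequences for large data, without uniqueness of the limit. Uniqueness in the class of inviscid limits was then proved by Kang and Vasseur \cite{KV} for a shock, by Huang, Wang, Wang and Wang \cite{HWWW} for a shock and a rarefaction, and by Chen, Kang and Vasseur \cite{CKV} for small $BV$ solutions; see \cite{MV} for the half line. For heat-conducting gases we mention \cite{HWY} on Riemann solutions, and the work of Faile, Lacroix-Violet and Vasseur \cite{FLV} on arbitrary bounded entropy profiles at constant pressure and velocity.

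In the negative direction, convex integration gives non-unique solutions in several dimensions \cite{CDK} and for some one-dimensional systems \cite{CVY,Kr}. These solutions are not known to be inviscid limits, and vanishing viscosity is the usual candidate for excluding them. A lack of selection by vanishing dissipation is known for passive scalars in rough prescribed velocity fields \cite{CCS}.

In this paper we show that the selection fails for \eqref{NS} itself, without force, boundary, vacuum or shock, and with a datum that does not depend on $\nu$. We measure convergence by the relative entropy
\[
\eta(U|\bar U)=\tfrac12(u-\bar u)^2+\bar\theta\,\Phi(v/\bar v)+c_v\bar\theta\,\Phi(\theta/\bar\theta),\qquad \Phi(z)=z-1-\log z,
\]
and we write $\operatorname{Var}_{\mathsf p}U=\sup_{x_0<x_1<\cdots}(\sum_i|U(x_{i+1})-U(x_i)|^{\mathsf p})^{1/\mathsf p}$.

\begin{theorem}\label{main}
Let $\gamma>1$ and $\mu,\kappa>0$. There is $\mathsf a\in(0,1)$ such that for every $\mathsf p>1$ and $\epsilon_0\in(0,1)$ there exist a datum $U_0$ and a family $\{U^\iota\}_{\iota\in\{0,1\}^{\mathbb N}}$ with the following properties.

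\smallskip
\noindent{\rm 1)} $U_0-U_*$ is supported in $[0,\epsilon_0]$ and smooth away from $x=0$, and
\[
\|U_0-U_*\|_{C^{\mathsf a}}+\operatorname{Var}_{\mathsf p}U_0\le\epsilon_0 .
\]

\noindent{\rm 2)} For each $\iota$ there is a sequence $\nu_N\to0$ such that the solutions of \eqref{NS} with datum $U_0$ satisfy
\begin{equation}\label{conv}
\lim_{N\to\infty}\ \operatorname*{ess\,sup}_{0\le t\le1}\int_\R\eta(U^{\nu_N}|U^\iota)\,dx=0 .
\end{equation}

\noindent{\rm 3)} Each $U^\iota\in C^{\mathsf a}([0,1]\times\R)$ is a weak solution of \eqref{E} with datum $U_0$ and $S_t=0$. Its velocity and pressure are locally Lipschitz for $t>0$. For every $T\in(0,1]$, the restrictions of the $U^\iota$ to $[0,T]\times\R$ form a set with the cardinality of the continuum.
\end{theorem}

\begin{corollary}\label{cor}
For this datum, $U^\nu$ has no limit in $\mathcal D'((0,T)\times\R)$ as $\nu\to0$, for any $T>0$. Data with this property are dense, in the uniform norm, among all continuous data with $v_0,\theta_0>0$ that equal a constant outside a compact set.
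\end{corollary}

\begin{remark}
The convergence \eqref{conv} also holds for the smooth solutions with any smooth data that equal $U_*$ for $|x|\ge2$ and lie uniformly within $\nu_N^K$ of $U_0$, where $K$ is a fixed integer. The theorem shows that a convergence theory for \eqref{NS} cannot allow small $\mathsf p$-variation in place of small total variation, for any $\mathsf p>1$. The variable entropy is essential to the construction, and we make no claim about the isentropic system.
\end{remark}

There are two key points in the proof. The first is the design of a \emph{resonator}. This is a weak oscillating entropy profile that traps a sound wave of frequency $2\omega$, the pump, and almost traps a wave of frequency $\omega$. The pump is parametrically unstable. A seed of size $\zeta$ in the second mode grows until, at a time proportional to $\log(1/|\zeta|)$, nearly all of the pump is converted and leaks out to the left, too slowly to form a shock. The release also sends a weak pulse of non-zero mean to the right. We place much larger resonators one after another in that direction. The phase at which the pulse reaches the next resonator determines the effective seed there, and hence the next release time.

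The second point concerns the viscous problem. The chain has unbounded sensitivity, so the resonators at and below the viscous scale could in principle decide the outcome, and we cannot compute their effect. We avoid this as follows. Heat conduction in the $N$-th entropy profile acts as a seed proportional to $\nu$, with a coefficient that we prove is non-zero. For a suitable range of $\nu$, the $N$-th resonator therefore releases early, before it can amplify anything sent by the smaller ones. Varying $\nu$ in this range moves the release time, and this is enough to reach any prescribed outcome.

The propagation of an error from arbitrarily small scales to large ones in finite time goes back to Lorenz \cite{Lo}. Chains in which one unstable configuration excites the next larger one appear in the non-uniqueness proofs for the incompressible Euler equations by Hou, Qin, Song and Zhang \cite{HQSZ} and by Choi \cite{Ch}. That entropy variations reflect sound resonantly and can prevent shocks is due to Majda and Rosales \cite{MR} and to Temple and Young \cite{TY}. Our profile combines the Pr\"ufer-variable construction of embedded eigenvalues (see \cite{Si}) with the zero mode of \cite{JR}. In the viscous step we use high-order approximate solutions as in \cite{Gr}, the relative entropy method \cite{Da}, and a local form of the representation of $v$ in \cite{KS}.

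Section 2 constructs the entropy profile and proves the basic linear estimate. Section 3 studies one resonator, and Section 4 links the resonators together. Section 5 treats the viscous problem. The main results are proved in Section 6.

\section{Reformulation and basic estimates}

\subsection{Reformulation of \eqref{NS}}
Let $g=\frac{\gamma+1}{2\gamma}$ and
\[
m=\frac{vp^{1/\gamma}}\gamma,\quad h=\int_1^p\sigma^{-g}d\sigma,\quad b=p^{-g},\quad q=p-1,\quad r=\gamma(1-p^{-1/\gamma}).
\]
Then $S=\gamma c_v\log(\gamma m)$. The quantities $b,q,r$ are functions of $h$, with $dq=dh/b$ and $dr=b\,dh$, so that
\begin{equation}\label{taylor}
b=1-gh+O(h^2),\quad q=h+\tfrac g2h^2+O(h^3),\quad r=h-\tfrac g2h^2+O(h^3).
\end{equation}
Put $W=(h,u)$ and $\A W=-(u_x/m,h_x)$. For smooth solutions, \eqref{NS} reads
\begin{equation}\label{NS2}
m_t=\nu\cG,\qquad b(h)W_t=\A W+\nu\cF,
\end{equation}
where, with $Q=\kappa(\theta_x/v)_x+\mu u_x^2/v$,
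\[
\cG=\frac{mQ}{\gamma c_v\theta},\qquad \cF=\Big(\frac{Q}{\gamma c_vpm},\ b\mu\big(\frac{u_x}v\big)_x\Big).
\]
For $\nu=0$ we have $m=m(x)$ and
\begin{equation}\label{E2}
b(h)W_t=\A W,\qquad\text{equivalently}\qquad mr_t+u_x=0,\quad u_t+q_x=0 .
\end{equation}
The state $U_*$ is $m=1$, $W=0$, and we always stay close to it. In particular $|W_x|$ and $|W_t|$ are comparable. A smooth solution of \eqref{E2} can be continued as long as $W$ is small and $W_t$ is bounded.

For $Y=(Y_h,Y_u)$ we write $|Y|^2=m|Y_h|^2+|Y_u|^2$ and
\[
Y_\pm=m^{1/4}Y_h\pm m^{-1/4}Y_u,\qquad \langle Y,Z\rangle=\int(mY_hZ_h-Y_uZ_u)\,dx .
\]
The operator $\A$ is formally symmetric for this bilinear form. If $bY_t=\A Y+F$, then on any interval
\begin{equation}\label{energy}
\frac d{dt}\int b|Y|^2dx=\int\big(b_t|Y|^2+2F\cdot Y\big)dx-\tfrac12\big[Y_+^2-Y_-^2\big].
\end{equation}
If $W$ solves \eqref{E2}, then $Y=\partial_t^kW$ solves
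\begin{equation}\label{lin}
bY_t=\A Y+BY+F
\end{equation}
with $|B|\le C_k|W_t|$, where $F$ is a sum of products of at least two time derivatives of order less than $k$. For $k=2$ we have $|F|\le C|W_t|^3$. Note that no derivative of $m$ occurs in \eqref{energy} or \eqref{lin}. Space derivatives are recovered from the equation.

Where $m=1$, we have $b\,\partial_tW_\pm\pm\partial_xW_\pm=0$. Thus, if $m-1$ and $W(0)$ are supported in $I=[x^-,x^+]$, then $W$ is an outgoing simple wave on each side of $I$, and
\begin{equation}\label{bc}
W_+(t,x^-)=0,\qquad W_-(t,x^+)=0 .
\end{equation}
With these boundary conditions, $\A$ generates a contraction semigroup on $L^2(I)$ and is symmetric for $\langle\cdot,\cdot\rangle$.

\subsection{The entropy profile}
Let $P$ be a large integer, let $\de$ be small, and put $L=P\log(1/\de)$. We write
\[
X\lesssim Y\quad\text{or}\quad X=\cO(Y)\qquad\text{if}\quad |X|\le\de^{-C}Y
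\]
with $C$ independent of $P$ and $\de$. The symbols $O$ and $o$ keep their usual meaning. The exponent $C$ may depend on the number of derivatives considered, and $\de$ is small in terms of $P$ and of that number. Before Section 5, a fixed number of derivatives suffices. We fix $P$ so large that each positive power of the number $\e$ below that is used for absorption dominates the corresponding factor $\de^{-C}$. Unless indicated otherwise, $\|\cdot\|$ is the norm of $L^2(I)$.

\begin{lemma}\label{cavity}
There are an interval $I$ of length $O(L/\de)$ and a smooth function $m$, equal to $1$ outside $I$ and within distance $10$ of its ends, with
\begin{equation}\label{msize}
\|m-1\|_{C^k}\le C_k\de L^2,\qquad \int|m_x|\,dx\le CL,
\end{equation}
such that $\A$, with the conditions \eqref{bc}, has the following properties.

\noindent{\rm 1)} It has simple eigenvalues $i\sigma_1=i\omega-\e$ and $i\sigma_2=2i\omega+\cO(\e^5)$, where $\omega$ is real,
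\[
\de^{2P}\lesssim\e\lesssim\de^{2P},\qquad \omega=1+\cO(\e^{1/2}).
\]
The spectral projection $\Pi$ onto these eigenvalues and their conjugates satisfies
\begin{equation}\label{decay}
\|\Pi\|\lesssim1,\qquad \|e^{t\A}(1-\Pi)\|\lesssim e^{-t/\tau_0}\quad\text{with }\tau_0\lesssim1 .
\end{equation}

\noindent{\rm 2)} The eigenfunctions $e_j=(h_j,u_j)$ are bounded in each $C^k$, and $\mathsf n_j:=\langle e_j,e_j\rangle=(1+o(1))/\de$. Within distance $10$ of the ends, $|e_1|\lesssim\e^{1/2}$ and $|e_2|\lesssim\e^5$. Moreover
\[
|h_1(x^-)|\gtrsim\e^{1/2},\qquad |e_1(x^+)|\lesssim\e^2,\qquad \Rea u_2=\cO(\e^5).
\]

\noindent{\rm 3)} There are real numbers $g_j=g/3+o(1)$ such that
\begin{equation}\label{coupling}
\frac g{\mathsf n_1}\langle2\bar h_1e_2-h_2\bar e_1,e_1\rangle=g_1+\cO(\e^{1/2}),\qquad
\frac g{\mathsf n_2}\langle h_1e_1,e_2\rangle=g_2+\cO(\e^{1/2}).
\end{equation}
Finally,
\begin{equation}\label{heat}
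\Big|\int h_1(\log m)_{xx}\,dx\Big|\ge\de .
\end{equation}
\end{lemma}

\noindent{\bf Proof.} Use the variable $y$ with $dy=\sqrt m\,dx$, and put $\beta=\frac14\partial_y\log m$. The equation $(i\sigma-\A)Y=F$ becomes
\begin{equation}\label{ZS}
Y_+'=-i\sigma Y_++\beta Y_-+F_+,\qquad Y_-'=i\sigma Y_-+\beta Y_+-F_- .
\end{equation}
For real $\sigma$ and $F=0$, it is solved by $Y_\pm=\rho e^{\mp i\vartheta}$ whenever
\[
\vartheta'=\sigma-\beta\sin2\vartheta,\qquad (\log\rho)'=\beta\cos2\vartheta .
\]

\smallskip
\noindent{\it Step 1. Construction.} Let $R=10L/\de$, let $I$ correspond to $|y|\le R+20$, and set
\[
\chi_1^0=\operatorname{sgn}(y)\mathbf 1_{[-L/\de,R]},\qquad \chi_2^0=\operatorname{sgn}(y)\mathbf 1_{[-R,R]} .
\]
Let $\chi_j\in C_c^\infty(-R,R)$ be obtained by smoothing the jumps of $\chi_j^0$ over unit intervals. Fix an odd $\beta_0\in C_c^\infty(-1,1)$ with $\int\beta_0\sin y\,dy=1$, and $\beta_1\in C_c^\infty(0,1)$ with $\int\beta_1=1$. Let $\omega_1=1$, and let $\omega_2\in[2-\de^2,2+\de^2]$ be a parameter. We define $\beta$ and $\vartheta_j$ together by
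\begin{gather*}
\beta=-2\de\sum_{j=1}^2\chi_j\cos2\vartheta_j+\de L^2\beta_0+c_*\beta_1(y-R),\\
\vartheta_j'=\omega_j-\beta\sin2\vartheta_j,\qquad\vartheta_j(0)=0 .
\end{gather*}
The constant $c_*$ is chosen so that $\int\beta=0$, and $m=\exp(4\int_{-\infty}^y\beta)$. Let $\rho_j$ be the amplitude associated with $\vartheta_j$, with $\rho_j(0)=1$.

Suppose that $k_1,k_2$ are bounded integers with $k_1+2k_2\ne0$, and that $a$ is bounded with variation $O(L)$. One integration by parts shows that the integral of $ae^{i(k_1\vartheta_1+k_2\vartheta_2)}$ over any subinterval of $[-R,R]$ is $O(L)$. This gives $c_*=O(\de L)$, the bounds \eqref{msize}, and
\begin{equation}\label{prufer}
\vartheta_j=jy+O(\de L^2),\qquad \log\rho_j=-\de\int_0^y\chi_j^0+O(\de L^2).
\end{equation}
In particular
\begin{equation}\label{beta}
\Big\|\beta+2\de\sum_j\chi_j^0\cos2jy\Big\|_{L^1}=O(\de L^3).
\end{equation}

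\smallskip
\noindent{\it Step 2. The resolvent.} We use the following reduction. Suppose $Z'=(\mathsf N+\mathsf P')Z$, where $\mathsf P$ is small and off-diagonal, with upper entry vanishing at the left end and lower entry vanishing at the right end. Then $\tilde Z=(1+\mathsf P)^{-1}Z$ satisfies \eqref{bc} if and only if $Z$ does, and
\begin{equation}\label{red}
\tilde Z'=\big(\mathsf N+O((|\mathsf N|+|\mathsf P'|)|\mathsf P|)\big)\tilde Z .
\end{equation}

First let $\sigma$ be real and at distance at least $\de^{1/2}$ from $\pm1,\pm2$. Put $Y_\pm=e^{\mp i\sigma y}Z_\pm$. By \eqref{beta} we can take $\mathsf N=0$ and $\mathsf P=O(\de^{1/2})$. The error in \eqref{red} is $O(\de^{1/2}L)$ in $L^1$, so $\|(i\sigma-\A)^{-1}\|\lesssim1$.

Next let $\sigma=j+\de\lambda$ with $j\in\{1,2\}$ and $|\lambda|\le\de^{-1/2}$. Negative frequencies follow by conjugation. Put $Y_\pm=e^{\mp ijy}Z_\pm$. We can now take
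\[
\mathsf N=\de\begin{pmatrix}-i\lambda&-\chi_j^0\\-\chi_j^0&i\lambda\end{pmatrix},\qquad \mathsf P=O(\de L^3),
\]
and the error in \eqref{red} is $O(\de^{1/2}L^4)$ in $L^1$.

The system $Z'=\mathsf NZ$ is explicit. Let $L_1/\de$ and $L_2/\de$ be the lengths of the intervals on which $\chi_j^0=-1$ and $\chi_j^0=1$. Put $k=\sqrt{1-\lambda^2}$ with $\Rea k\ge0$, and $\mathsf c_i=\cosh kL_i$, $\mathsf s_i=k^{-1}\sinh kL_i$. The solutions satisfying the left and the right boundary condition have, at $y=0$, the values $(\mathsf s_1,\mathsf c_1+i\lambda\mathsf s_1)$ and $(\mathsf c_2+i\lambda\mathsf s_2,\mathsf s_2)$. Their Wronskian is
\[
\Delta=(\mathsf c_1+i\lambda\mathsf s_1)(\mathsf c_2+i\lambda\mathsf s_2)-\mathsf s_1\mathsf s_2 .
\]
For real $|\lambda|\ge1$ we have $|\mathsf c_i+i\lambda\mathsf s_i|^2=1+\mathsf s_i^2$, hence $|\Delta|\ge1$. For real $|\lambda|\le1$ we have $\operatorname{Im}\Delta=\lambda k^{-1}\sinh k(L_1+L_2)$. For complex $|\lambda|\le1/L$,
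\[
\Delta=\frac{e^{k(L_1+L_2)}}{4k^2}\big(2i\lambda(k+i\lambda)+O(e^{-L})\big).
\]
Thus $\Delta$ has exactly one zero in $|\lambda|<1/L$. On the circle $|\lambda|=1/L$, and for real $|\lambda|\ge1/L$, we have $|\Delta|\ge cL^{-1}e^{(L_1+L_2)\Rea k}$.

For these $\lambda$, the transfer matrix over a length $w/\de$ is bounded by $C(1+w)e^{w\Rea k}$ where $\chi_j^0=\pm1$, and by $C$ where $\chi_j^0=0$. So the Green kernel is $O(L^5)$, and the error in \eqref{red} is absorbed by a Neumann series. This gives $\|(i\sigma-\A)^{-1}\|\lesssim1$. The same argument applies when the error is multiplied by a number in $[0,1]$, so the number of zeros of the Wronskian inside the circle does not change.

Hence each disc $|\sigma-j|<\de/L$ contains exactly one $\sigma_j$ for which $i\sigma_j$ is an eigenvalue. It is simple, and its Riesz projection $\Pi_j$ has norm $\lesssim1$. By the maximum principle, the resolvent on the range of $1-\Pi$ is bounded by some $\tau_0\lesssim1$ on the whole imaginary axis. A contraction semigroup on a Hilbert space with such a resolvent bound has norm at most $e^{\pi/2-t/\tau_0}$ \cite{We}. This proves \eqref{decay}.

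\smallskip
\noindent{\it Step 3. The eigenfunctions.} Let $\chi\in C_c^\infty(I)$ vanish within distance $9$ of the ends and equal $1$ at distance at least $10$ from them. Put
\[
e_j^0=\rho_j\big(m^{-1/4}\cos\vartheta_j,\,-im^{1/4}\sin\vartheta_j\big),\qquad e_j=\Pi_j(\chi e_j^0).
\]
By \eqref{prufer}, $(i\omega_j-\A)(\chi e_j^0)$ is $O(\de^P)$ for $j=1$ and $O(\de^{10P})$ for $j=2$. Step 2 therefore gives
\begin{equation}\label{quasi}
\|e_1-e_1^0\|_{H^1}+|\sigma_1-1|\lesssim\de^P,\qquad \|e_2-e_2^0\|_{H^1}+|\sigma_2-\omega_2|\lesssim\de^{10P}.
\end{equation}
The continuous map $\omega_2\mapsto2\Rea\sigma_1$ sends $[2-\de^2,2+\de^2]$ into itself. We take a fixed point and write $\sigma_1=\omega+i\e$.

By \eqref{energy}, $\e\|e_1\|^2=|h_1(x^-)|^2+|h_1(x^+)|^2\lesssim\de^{2P}$. Gr\"onwall's inequality in \eqref{red} bounds $|e_1|$ at $y=0$ by $Ce^L|e_1(x^-)|$. So $|h_1(x^-)|\ge c\de^P$ and $\e\gtrsim\de^{2P}$. On $0<y<R$, the functions $Z_e=\tilde Z_++\tilde Z_-$ and $Z_o=\tilde Z_+-\tilde Z_-$ associated with $e_1$ satisfy
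\[
Z_e'=-\de Z_e+o(\de)|\tilde Z|,\qquad Z_o'=\de Z_o+o(\de)|\tilde Z| .
\]
The inequality $|Z_o|\le2|Z_e|$ holds at $y=R$ and persists as $y$ decreases. Hence $|e_1(x^+)|\le Ce^{-\de R/2}\lesssim\e^2$.

With $e_j^0$ in place of $e_j$, the numbers $\mathsf n_j$ and the brackets in \eqref{coupling} are real. By \eqref{prufer}, they are given to leading order by $\int e^{-2\de|y|}dy=1/\de$ and by
\[
\langle h_1e_2,e_1\rangle\sim\int e^{-3\de|y|}\cos^2y\,dy\sim\frac1{3\de},\qquad
\langle h_2\bar e_1,e_1\rangle\sim\int e^{-3\de|y|}\cos^22y\,dy\sim\frac1{3\de}.
\]
Together with \eqref{quasi}, this proves 2) and \eqref{coupling}. Finally, an integration by parts gives
\[
\int h_1(\log m)_{xx}dx=4\int\beta m^{1/4}\rho_1\sin\vartheta_1\,dy+\cO(\e^{1/2}).
\]
The term with $\beta_0$ contributes $(4+o(1))\de L^2$. The other terms contribute $O(\de L)$, by the bound on oscillatory integrals in Step 1. This proves \eqref{heat}. \hfill$\Box$

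\medskip
By symmetry, for real $Y$ we have
\[
\Pi Y=2\Rea\sum_jz_j(Y)e_j,\qquad z_j(Y)=\langle Y,e_j\rangle/\mathsf n_j .
\]
The cut-off $\chi$ of Step 3 is kept in what follows.

\subsection{The basic estimate}
The next lemma extends \eqref{decay} to a variable sound speed, without loss of derivatives.

\begin{lemma}\label{key}
There is $T_0\lesssim1$ with the following property. Let $Y$ solve \eqref{lin} on $[s,t]\times I$, where $b$ is smooth and
\[
|b-1|+|\nabla b|+|B|\le\varrho,\qquad \e\le\varrho\le\e^{1/2}.
\]
Let $f=(Y_+(\cdot,x^-),Y_-(\cdot,x^+))$ be the incoming data. Suppose that $\cD$ bounds $\sup\|F\|$ and the $L^2$ norm of $f$ on unit time intervals. Then
\begin{gather}
\|(1-\Pi)Y(t)\|\lesssim\varrho\|Y(t-T_0)\|+\cD\qquad\text{if }t\ge s+T_0,\label{key1}\\
\sup_{[s,t]}\|Y\|\lesssim\|Y(s)\|+\sup_{[s,t]}\|\Pi Y\|+\cD .\label{key2}
\end{gather}
\end{lemma}

\noindent{\bf Proof.} Take $T_0=\tau_0\log(1/\e)+2$. By \eqref{energy}, the bound \eqref{key2} follows from \eqref{key1}, and it suffices to prove \eqref{key1} on $[0,T_0]$ with $B=F=f=0$. Extend $b$ to $\R$ with comparable bounds, extend $Y(0)$ by zero, and assume $\|Y(0)\|=1$. The equation is then
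\[
(b\partial_t\pm\partial_y)Y_\pm=\pm\beta Y_\mp\qquad\text{on }[0,T_0]\times\R .
\]
Let $(b\partial_t\pm\partial_y)y_\pm=0$ with $y_\pm(0,y)=y$, and set
\[
\Theta(t,y)=(\tilde t,\tilde y)=\tfrac12(y_--y_+,\ y_-+y_+).
\]
This map is the identity at $t=0$, and it is $\cO(\varrho)$-close to the identity in $C^1$. Moreover $b\partial_t\pm\partial_y=(\partial_yy_\mp)(\partial_{\tilde t}\pm\partial_{\tilde y})$. Let $Y^0$ be the solution with $b=1$ and the same datum. Then $Y^0\circ\Theta$ solves the equation for $Y$ up to a term of order zero with coefficient $\cO(\varrho)$. By \eqref{energy}, $Y-Y^0\circ\Theta=\cO(\varrho)$ in $L^2(\R)$.

Write $Y^0=Y^1+Y^2$, where $Y^1=e^{t\A}\Pi Y(0)$ is continued outside $I$ as an outgoing wave. Near $I$ the derivatives of $Y^1$ are $\cO(1)$, so $Y^1\circ\Theta-Y^1=\cO(\varrho)$ on $I$. The function $Y^2$ has no incoming component outside $I$. Hence, on the space-like curve $\Theta(\{T_0\}\times I)$, it is determined by its values on $\{T_0-2\}\times I$. These are $\cO(\e)$ in $L^2$ by \eqref{decay}, and the energy identity gives the same bound on the curve. Thus $Y(T_0)=Y^1(T_0)+\cO(\varrho)$ in $L^2(I)$. \hfill$\Box$

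\section{Estimates for a single resonator}

Put $\ell=\de\e$. We work on the time interval $[0,2/\ell]$, whose length is $\lesssim1/\e$. For a parameter $t_0\in[0,7]$, let $\varphi(t)=\omega(t+t_0)$. The pump, the seed direction and the unstable coordinate are
\begin{gather*}
\mathbf W=(\mathbf h,\mathbf u)=\frac{4\e}{g_1}\Rea(e^{2i\varphi}e_2),\qquad \mathbf e=2\chi\Rea(e^{i\varphi(0)+i\pi/4}e_1),\\
\Lambda_tY=\Rea\big(e^{-i\varphi(t)-i\pi/4}z_1(Y)\big).
\end{gather*}

\subsection{The release of the pump}

\begin{lemma}\label{bomb}
Let $V$ be smooth, supported in $I$ at distance at least $1$ from the ends, and such that $V=\mathbf W(0)+\cO(\e^2)$ on $I$ with all derivatives. For $|\zeta|\le9\e^{3/2}/g$, the solution $W$ of \eqref{E2} with datum $V+\zeta\mathbf e$ is smooth on $[0,2/\ell]\times\R$. There is a release time $t_*\in[0,2/\ell]$, continuous in $\zeta$, such that the following holds with $t_e=t_*+3\e^{-1}\log(1/\e)$. All the bounds $\cO$ hold also for derivatives.

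\noindent{\rm 1)} On $I$, we have $|W|+|W_t|\le C_0\e$ with $C_0=C_0(\gamma)$, and $(1-\Pi)W=\cO(\e^2)$. Moreover
\[
W=\mathbf W+\cO(\e^{3/2})\ \text{ for }t\le t_*,\qquad W=\cO(\e^{3/2})\ \text{ for }t\ge t_e .
\]

\noindent{\rm 2)} Outside $I$, we have $W=\cO(\e^{3/2})$. The bound improves to $\cO(\e^2)$ on the right of $I$ for all $t$, and on the left of $I$ for $t\le t_*$.

\noindent{\rm 3)} If $0<t_*<2/\ell$, then $\Lambda_{t_*}W(t_*)=\pm(3/g+o(1))\e^{3/2}$. For either sign and any closed interval $J\subset(0,2/\ell)$, there is an interval of values of $\zeta$ that have this sign and whose release times fill exactly $J$.

\noindent{\rm 4)} For some $\zeta=\cO(\e^2)$, we have $t_*=2/\ell$ and $W=\mathbf W+\cO(\e^2)$ on $[0,3/(2\ell)]\times I$.
\end{lemma}

\noindent{\bf Proof.} {\it Step 1. Reduction.} Write $z_j=z_j(W)$. Assume, as a bootstrap hypothesis, that $|z_j|\le20\e/g$ and that $|W|+|W_t|\le\e^{3/4}$ on $I$. We have $W_t=\A W+\cN$ with $\cN=(1-b)W_t$, and so
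\begin{equation}\label{proj}
\Pi\partial_t^kW=\A\Pi\partial_t^{k-1}W+\Pi\partial_t^{k-1}\cN .
\end{equation}
Apply \eqref{key2} to $W,W_t,W_{tt},\dots$ in turn. The top derivative enters the right side of \eqref{proj} with the small factor $1-b$, and the products in \eqref{lin} are estimated by Sobolev's inequality. We obtain $\|\partial_t^kW\|\lesssim\e$. This improves the second bootstrap hypothesis, and gives $\|\partial_t^k\cN\|\lesssim\e^2$. By Duhamel's formula and \eqref{decay}, $(1-\Pi)W=\cO(\e^2)$ with all derivatives. It follows that
\[
\dot z_j=i\sigma_jz_j+z_j(\cN),\qquad \cN=4g\,\Rea\Big(\sum_kz_kh_k\Big)\Rea\Big(\sum_kik\omega z_ke_k\Big)+\cO(\e^3).
\]
The only resonant monomials are $z_2\bar z_1$ for $j=1$ and $z_1^2$ for $j=2$. We remove the others, up to $\cO(\e^3)$, by adding quadratic polynomials to the $z_j$. Write the new variables $\tilde z_j=z_j+\cO(\e^2)$ as
\[
\tilde z_1=\frac{\e}{\sqrt{g_1g_2}}e^{i\varphi+i\pi/4}a_1,\qquad \tilde z_2=\frac\e{g_1}e^{2i\varphi}a_2 .
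\]
In the slow time $\e t\le2/\de$, Lemma \ref{cavity} gives
\begin{equation}\label{ode}
a_1'=-a_1+a_2\bar a_1+\cO(\e^{1/2}|a_1|+\e),\qquad a_2'=-a_1^2+\cO(\e^{1/2}|a_1|^2+\e).
\end{equation}
The initial values are $a_1(0)=\sqrt{g_1g_2}\,\zeta/\e+\cO(\e)$ and $a_2(0)=2+\cO(\e)$. Since $(|a_1|^2+|a_2|^2)'\le\cO(\e^{1/2})$, the first bootstrap hypothesis is improved as well.

By Lemma \ref{cavity}, the boundary values of $W$ and of its derivatives are $\cO(\e^{1/2}|z_1|+\e^2)$ at $x^-$ and $\cO(\e^2)$ at $x^+$. Simple waves of size $\cO(\e^{3/2})$ keep their bounds for times $\lesssim1/\e$. So $W$ exists on the whole time interval.

\smallskip
\noindent{\it Step 2. Before the release.} Write $a_j=\xi_j+i\tilde\xi_j$. Let $t_*$ be the first time at which $|\xi_1|\ge\e^{1/2}$, or $2/\ell$ if there is none. Up to $t_*$, \eqref{ode} gives
\[
a_2=2+\cO(\e),\qquad\tilde\xi_1=\cO(\e),\qquad \xi_1'=\xi_1+\cO(\e).
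\]
This proves the bounds for $t\le t_*$. The threshold is crossed transversally. Hence $t_*$ is continuous, and the sign of $\xi_1(t_*)$ is locally constant where $t_*<2/\ell$. At the two ends of the range of $\zeta$ we have $t_*=0$, with opposite signs. As $\zeta$ moves inward from either end, $t_*$ must therefore reach $2/\ell$ before the sign can change. This proves 3). When $t_*=2/\ell$, we integrate the equation for $\xi_1$ backward and get $\xi_1=\cO(\e)$ for $t\le3/(2\ell)$. This proves 4).

\smallskip
\noindent{\it Step 3. After the release.} As long as $\xi_2\ge-1/2$, the identity
\[
(2\tilde\xi_1^2+\tilde\xi_2^2)'=-4(1+\xi_2)\tilde\xi_1^2+\cO(\e^{1/2})(|\tilde\xi_1|+|\tilde\xi_2|)
\]
shows that $\tilde\xi_j=\cO(\e^{1/2})$. Then
\[
\xi_1'=(\xi_2-1)\xi_1+\cO(\e^{1/2}|\xi_1|+\e),\qquad \xi_2'=-\xi_1^2+\cO(\e^{1/2}).
\]
So $\xi_1^2+(\xi_2-1)^2=1+\cO(\e^{1/2})$, and the condition $\xi_2\ge-1/2$ persists. Suppose that $\xi_1(t_*)>0$; the other case is symmetric. We have $\xi_1'\ge\xi_1/2$ until $\xi_1=1/2$, which takes a slow time at most $\log(1/\e)$. The polar angle $\phi$ of the point $(\xi_2-1,\xi_1)$ satisfies $\phi'=\sin\phi+\cO(\e^{1/2})$. After a further slow time $\log(1/\e)+C$ it equals $\pi+\cO(\e^{1/2})$, and it stays there. Hence $a_j=\cO(\e^{1/2})$ for $t\ge t_e$. \hfill$\Box$

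\medskip
We now define the resonator. Take first $t_0=0$ and $V=\chi\mathbf W(0)$, and let $\overline W$ be the solution in part 4). For a general $t_0\in[0,7]$, the datum $V=\overline W(t_0)$ satisfies the hypotheses of the lemma. We denote the solution with datum $\overline W(t_0)+\zeta\mathbf e$ by $W^\zeta$, and call $(W^\zeta,m)$ the \emph{resonator with seed $\zeta$}. In particular $W^0(t)=\overline W(t+t_0)$ does not release before the time $1/\ell$. All estimates are uniform in $t_0$, which will be fixed in Lemma \ref{phase}.

\subsection{The linearized problem}

\begin{lemma}\label{dich}
Let $Y$ solve \eqref{lin} on $[s,T]\times I$, where $0\le s<T\le2/\ell$, with incoming data $f$. Let $\cD=\sup(\|F\|+|f|)$, and assume that
\[
b=1-g\mathbf h+\cO(\e^{3/2})\ \text{ in }C^1,\qquad BY=gY_h\mathbf W_t+\cO(\e^{3/2}|Y|).
\]
There is a quantity $\alpha(t)=\Lambda_tY(t)+\cO(\e\|Y(t)\|)$, which is linear in $Y(t)$ and continuous in $b(t,\cdot)$, such that
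\begin{gather}
\sup_{[s,t]}\|Y\|\lesssim|\alpha(t)|+\|Y(s)\|+\cD/\e,\label{d1}\\
\dot\alpha=\e\alpha+\cO\big(\e^{3/2}|\alpha|+(\e^{3/2}+\e\mathbf 1_{t\le s+T_0})\|Y(s)\|+\cD\big),\label{d2}\\
e^{-\e(t-s)}\alpha(t)=\alpha(s)+\cO\big(\e^{1/2}\|Y(s)\|+\cD/\e\big).\label{d3}
\end{gather}
\end{lemma}

\noindent{\bf Proof.} The numbers $\hat z_j=z_j(bY)$ satisfy
\[
\frac{d\hat z_j}{dt}=i\sigma_j\hat z_j+g\,z_j\big((i\sigma_j\mathbf h-\mathbf h_t)Y+Y_h\mathbf W_t\big)+\cO(\e^{3/2}\|Y\|+\cD).
\]
In the second term, replace $Y$ by $2\Rea\sum\hat z_ke_k$. By \eqref{coupling}, the only resonant contribution is $2i\e(1+\cO(\e^{1/2}))e^{2i\varphp}\,\overline{\hat z_1}$, in the equation with $j=1$. A linear change of variables, $\cO(\e)$-close to the identity, removes the others. Write the new variables as $e^{i\varphi+i\pi/4}(\alpha+i\tilde\alpha)$ and $e^{2i\varphi}\alpha_2$, with $\alpha$ and $\tilde\alpha$ real. Then
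\[
\dot\alpha=\e\alpha+\cO(\mathcal R),\qquad\dot{\tilde\alpha}=-3\e\tilde\alpha+\cO(\mathcal R),\qquad\dot\alpha_2=\cO(\mathcal R),
\]
where $\mathcal R=\e^{3/2}\|Y\|+\e\|(1-\Pi)Y\|+\cD$. By \eqref{key1},
\[
\int_s^t\mathcal R\lesssim\e^{1/2}\sup_{[s,t]}\|Y\|+\cD/\e .
\]
Integrate the first equation backward from $t$ and the other two forward from $s$. Inserting the result in \eqref{key2} gives \eqref{d1}. Then \eqref{d1} and \eqref{key1} bound $\mathcal R$ as claimed in \eqref{d2}. Integrating \eqref{d2} gives \eqref{d3}. \hfill$\Box$

\medskip
The difference $D=\tilde W-W$ of two solutions of \eqref{E2} satisfies
\begin{equation}\label{diff}
b(\tilde h)D_t=\A D-(b(\tilde h)-b(h))W_t .
\end{equation}
So the lemma applies to $W^\zeta-W^0$. Using also \eqref{energy} on $\R$, we find for $0<t_*\le1/\ell$ that
\begin{equation}\label{seed}
\zeta=\pm\big(\tfrac3g+o(1)\big)\e^{3/2}e^{-\e t_*},\qquad \|(W^\zeta-W^0)(t)\|_{L^2(\R)}\le e^{-\e(t_*-t)}\quad(t\le t_*).
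\end{equation}
The sign is the one in Lemma \ref{bomb}, part 3).

The linearization of \eqref{E2} at $W$ is \eqref{lin} with $b=b(h)$ and $BY=-b'(h)Y_hW_t$. Let $B^*$ be the transpose of $B$ for $\langle\cdot,\cdot\rangle$. For $W$ as in Lemma \ref{bomb} and $T\le t_*$, define $\Psi$ on $[0,T]\times\R$ by
\[
-(b\Psi)_t=\A\Psi+B^*\Psi,\qquad \Psi(T)=e^{-\e T}\chi\Rea\big(\mathsf n_1^{-1}e^{-i\varphi(T)-i\pi/4}e_1\big).
\]
Solutions of the linearized equation on $\R$ then satisfy
\begin{equation}\label{dual}
\frac d{dt}\langle bY,\Psi\rangle=\langle F,\Psi\rangle .
\end{equation}

\begin{lemma}\label{adj}
The function $\Psi$ and its derivatives are $\cO(e^{-\e(t+\dist(x,I))})$, and
\begin{equation}\label{adj1}
e^{\e t}\Psi(t)=\Rea\big(\mathsf n_1^{-1}e^{-i\varphi(t)-i\pi/4}e_1\big)+\cO(\e^{1/2})\qquad\text{in }L^2(I).
\end{equation}
We have $\Psi_+=0$ on the left of $I$ and $\Psi_-=0$ on the right of $I$. There is a complex number $c$ with $|c|\gtrsim\e^{1/2}$ such that, for $x\le x^-$ and $\tau:=t+x^--x\le T-T_0-1$,
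\begin{equation}\label{adj2}
\Psi_h(t,x)=e^{-\e\tau}\big(\Rea(ce^{-i\omega\tau})+o(|c|)\big).
\end{equation}
\end{lemma}

\noindent{\bf Proof.} On the left of $I$ we have $W_+=0$. There $(BY)_+=0$, and the adjoint equation gives $b\,\partial_t\Psi_+=\partial_x\Psi_+$. So $\Psi_+=0$ there, and then $(b\Psi_-)_t+\partial_x\Psi_-=0$. The right side of $I$ is symmetric.

In particular, a solution of the homogeneous linearized equation that is supported in $I$ at time $t$ has no incoming data later. Applying \eqref{dual}, \eqref{d1} and \eqref{d3} to all such solutions gives \eqref{adj1}.

In reversed time, $\Psi$ solves an equation of the form \eqref{lin} on $I$ with no incoming data. Apply \eqref{key1} to its time derivatives in turn, and estimate their projections as in \eqref{proj}. We obtain $\|\partial_t^k\Psi\|\lesssim e^{-\e t}$, and $(1-\Pi)\Psi=\cO(\e e^{-\e t})$ in $H^1(I)$ for $t\le T-T_0$. The coefficients $z_j(\Psi)$ are given by \eqref{adj1}. Since $|h_1(x^-)|\gtrsim\e^{1/2}$ and $|e_2(x^-)|\lesssim\e^5$, this proves \eqref{adj2} at $x=x^-$.

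For $x<x^-$, the conservation law for $\Psi_-$ gives $\Psi_-(t,x)=\varsigma_t\,\Psi_-(\varsigma,x^-)$, where $\varsigma(t,x)$ is the time at which the right-going characteristic reaches $x^-$. Since $b-1=\cO(\e^2)$ there, $\varsigma=\tau+\cO(\e)$ with all derivatives. The remaining claims follow. \hfill$\Box$

\subsection{The signal sent to the right}

\begin{lemma}\label{emit}
Suppose $\de^{-1/2}/\e\le t_*\le1/(2\ell)$, and let $f(t)=W^\zeta_+(t,x^+)$. Put $E=\|\overline W(0)\|^2$, so that $E\ge\e^2$. For every $\psi\in C_c^3([0,1))$,
\[
\int_0^{1/\ell}\psi(\ell t)f(t)\,dt=-\frac{gE}4\Big(\psi(\ell t_*)+O\big(\de^{1/2}\|\psi\|_{C^3}\big)\Big).
\]
\end{lemma}

\noindent{\bf Proof.} Write $W=W^\zeta$. The exact energy $\int_I(2m\int_0^rq\,dr+u^2)dx$ equals $\|W\|^2+\cO(\e^3)$, and its flux is $2qu$. Hence
\[
2\int_0^th(\cdot,x^-)^2=E-\|W(t)\|^2+\cO(\e^3).
\]
So $E-\|W\|^2$ is $\cO(\e^3)$ before $t_*$, is $E+\cO(\e^3)$ after $t_e$, and is $O(E)$ in between.

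Let $M=\int_I(mr+u)dx$ and $\mathsf F(t)=\int_0^tf$. The flux of $M$ is $u+q$. By \eqref{bc} and \eqref{taylor},
\begin{equation}\label{mass}
\mathsf F(t)=M(0)-M(t)+\tfrac g4\big(E-\|W(t)\|^2\big)+\cO(\e^3).
\end{equation}
Up to an exponentially small error, $M(0)$ is the value of $M$ for $\overline W(0)$. Indeed, $\zeta$ is exponentially small by \eqref{seed}, and no wave leaves $I$ before the time $t_0$. Integrating the eigenvalue equation gives $\int_I(mh_j+u_j)dx=\cO(\e^2)$. The velocity in $\overline W(0)$ is $\cO(\e^2)$. Therefore
\[
M(0)=-\tfrac g2E+\cO(\e^{5/2}).
\]

Let $[\,\cdot\,]$ denote convolution in time with an even mollifier of width $w=\e^{-1/4}$, and let $t\ge w$. We have $\dot z_j=i\sigma_jz_j+\cO(\e^2)$ and $(1-\Pi)W=\cO(\e^2)$. Repeated integration by parts shows that $[z_j^2]$, $[W_t]$ and $[r_t]$ are $\cO(\e^{9/4})$. By \eqref{E2}, the same is true of $\partial_x[q]$ and $\partial_x[u]$. Now $q+u=\cO(\e^3)$ at $x^-$, and $q-u=\cO(\e^3)$ at $x^+$. Hence $[q]$ and $[u]$ are $\cO(\e^{9/4})$ on $I$. Also
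\[
r=q-gh^2+\cO(\e^3),\qquad 2\int_Imh^2dx=\|W\|^2+2\Rea\sum_j\mathsf n_jz_j^2+\cO(\e^4).
\]
Thus $[M]=-\frac g2[\|W\|^2]+\cO(\e^{9/4})$, and \eqref{mass} becomes
\[
[\mathsf F]=-\tfrac g4\big(E-[\|W\|^2]\big)+\cO(\e^{9/4}).
\]
The integral in the lemma equals $-\ell\int\psi'(\ell t)\mathsf F\,dt$. Since $|\mathsf F(t)|\lesssim\e^2t$, we may discard the times $t\le w$ and replace $\mathsf F$ by $[\mathsf F]$, at a cost $\cO(\e^{5/2}\|\psi\|_{C^3})$. The result follows, because $\ell(t_e-t_*+2w)\le\de^{1/2}$. \hfill$\Box$

\section{Construction of the chain}

Fix a small $\de_0$, and define for $n\ge1$
\begin{equation}\label{scales}
\de_1=e^{-1/\de_0},\qquad \de_{n+1}=\exp(-\de_{n-1}^2/\de_n),\qquad d_n=\de_{n-1}.
\end{equation}
By induction,
\begin{equation}\label{scales2}
1/\de_{n-1}\le\log^2(1/\de_n),\qquad \log(1/\de_{n+1})\ge d_n^3/\de_n\ge\de_n^{-1/2}.
\end{equation}
Let $\e_n,\ell_n,L_n$ correspond to $\de=\de_n$. The $n$-th resonator is the resonator of Section 3 with this value of $\de$, rescaled by the factor $\ell_n$ in $t$ and $x$. We translate it to an interval $I_n$, in such a way that $I_{n+1}$ lies at distance $d_n$ to the left of $I_n$ and the intervals accumulate at $0$.

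After rescaling, the growth rate is $1/\de_n$, and Lemma \ref{bomb} covers the times $t\le2$. We denote the rescaled release time by $T_n$, and put $T_n^e=T_n+3\de_n\log(1/\e_n)$. For a resonator standing alone, $|W_t|\le C_0/\de_n$ on $[0,T_n^e]\times I_n$, and $|W_t|\le\e_n^{1/4}$ elsewhere. Let $m_n$ be the profile formed by the first $n$ resonators.

\begin{theorem}\label{chain}
For $n\le N$, prescribe a sign and a closed interval $J_n\subset[d_n^3,1.6d_n]$ of length at least $d_n^3$. Assume $J_n\subset[1.2d_n,1.6d_n]$ for $n<N$. Then there are smooth solutions $(W_n,m_n)$ of \eqref{E2} on $[0,1]\times\R$, for $n\le N$, each depending only on the first $n$ prescriptions, with the following properties.

\noindent{\rm 1)} The datum of $W_n$ consists of the first $n$ resonators. The first $n-1$ seeds are zero. The last seed $\zeta_n$ has the prescribed sign and a release time $T_n\in J_n$.

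\noindent{\rm 2)} With $W_0=0$, we have $\|W_n-W_{n-1}\|_{L^\infty}\le\ell_n^{1/4}$ and
\begin{equation}\label{lip}
\|\partial_tW_n(t)\|_{L^\infty}\le1+\sum_{k\le n}\Big(\de_k+\frac{C_0}{\de_k}\mathbf 1_{t\le T_k^e}\Big).
\end{equation}
\end{theorem}

Two consequences will be used repeatedly. By finite speed of propagation, $W_n$ is the sum of $n$ non-interacting resonators for $t\le2d_n$. By \eqref{lip} and \eqref{scales2},
\begin{equation}\label{late}
\int_{T_n}^1\|\partial_tW_n\|_{L^\infty}dt\le\de_n^{-1/4}.
\end{equation}

\noindent{\bf Proof.} We argue by induction, with the additional claim that
\begin{equation}\label{left}
|\partial_tW_n|\le\de_1+\sum_{k<n}d_k\quad\text{at the left end of }I_n .
\end{equation}
The right side is at most $3\de_0$. So the simple wave on the left of $I_n$ is smooth up to $t=1$, with $|\partial_tW_n|\le6\de_0$. The case $n=1$ is Lemma \ref{bomb}.

Suppose that $W=W_n$ has been constructed, with $n<N$. We drop the index $n$ from $\de,\e,\ell,d,I,T$, and mark the quantities of level $n+1$ by $\sharp$. Thus $d_\sharp=\de$, and $\ls$ and $\cO_\sharp$ allow factors $\de_\sharp^{-C}$. By \eqref{scales} and \eqref{scales2},
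\begin{equation}\label{neg}
\e^{-C}\exp(C\de^{-1/4})\le\de_\sharp^{-1/4},\qquad e^{-(T-d)/\de}\le\ell_\sharp^{10}.
\end{equation}
The lemmas of Sections 2 and 3 are applied on $I$ in the variables of the $n$-th resonator. Changing variables costs powers of $\ell$, which are $\ls1$.

By Lemma \ref{bomb}, there is an interval $\mathcal Z$ of seeds for the new resonator that have the prescribed sign and whose release times $T_\sharp$ fill $J_{n+1}$. For a seed in $\mathcal Z$, let $W^\sharp$ be the solution with the datum described in 1), and put $D=W^\sharp-W$. Let $x_0$ be the right end of $I_\sharp$, and let $\Omega=I_\sharp\cup[x_0,\infty)$.

\smallskip
\noindent{\it Step 1. Estimates on $I$.} For $t\le2d_\sharp$, $W^\sharp$ is a sum of non-interacting resonators. The new one has finished its release by the time $t_1=1.7d_\sharp$. We make the bootstrap assumption
\begin{equation}\label{boot}
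|D|+|D_t|\le\de_\sharp\qquad\text{on }\Omega\text{ for }t\ge t_1 .
\end{equation}
It holds strictly on $[t_1,2d_\sharp]$, and the same bound holds on $x\ge x_0$ for $t\le t_1$. It implies \eqref{left} at level $n+1$, since the bound for the simple wave $W$ grows by at most $C\de_0^2d$ over the distance $2d$. So $W^\sharp$ stays smooth while \eqref{boot} holds.

By \eqref{diff}, Lemma \ref{dich} applies to $D$ on $I$ for $t\le T$. Let $\alpha$ be the corresponding coordinate. We consider times $t\le T$ up to which \eqref{boot} holds and
\begin{equation}\label{alpha}
|\alpha|\le\ell_\sharp .
\end{equation}

No wave enters $I$ from the right. Between $x_0$ and $I$ the sound speed is $1+\cO(\e^2)$. So a right-going characteristic that reaches $I$ by the time $T$ either starts at $t=0$ and carries the value zero, or leaves $x_0$ before the time $0.7d$. Until that time, the solution near $I_\sharp$ is the new resonator standing alone. By Lemma \ref{bomb}, the signal $f_0$ which that resonator emits at $x_0$ satisfies
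\[
|f_0|\ls\ell_\sharp^2,\qquad|\dot f_0|\ls\ell_\sharp,\qquad|\ddot f_0|\ls1 .
\]
Along these characteristics we therefore have $|W^\sharp_+|\ls\ell_\sharp^2$ and $|\partial_tW^\sharp_+|\ls\ell_\sharp$. On $I$, $D(0)$ is negligible by \eqref{seed} and \eqref{neg}. Hence \eqref{d1} gives, in the variables of the $n$-th resonator,
\begin{equation}\label{DI}
\sup_{[0,t]}\|D\|\le\de^{-C}|\alpha(t)|+\cO_\sharp(\ell_\sharp^2).
\end{equation}

Let $H=1+\sup_{[t_1,t]}\|W^\sharp_{tt}\|_{L^2(\Omega)}$. Between $x_0$ and $I$,
\[
(b^\sharp\partial_t+\partial_x)\partial_t^2W^\sharp_+=-2b^\sharp_t\,\partial_t^2W^\sharp_+-b^\sharp_{tt}\,\partial_tW^\sharp_+ ,
\]
and for $t\le t_1$ we have $|W^\sharp_{tt}|\ls1$ there. So the incoming data for $W^\sharp_{tt}$ on $I$ are $\ls1+\ell_\sharp H$ in $L^2(0,t)$. By \eqref{key2} and \eqref{proj},
\begin{equation}\label{HI}
\|W^\sharp_{tt}\|_{L^2(I)}\ls1+\ell_\sharp H .
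\end{equation}

\smallskip
\noindent{\it Step 2. Closing the bootstrap.} At the time $t_1$, Lemma \ref{bomb} gives $\|W^\sharp_{tt}\|_{L^2(\Omega)}\ls1$ and $\|D\|_{L^2(\R)}\ls\ell_\sharp$. Here we use that the released wave has already left $\Omega$. For $t_1\le t\le T$, both $|W_t|$ and $|W_t^\sharp|$ are at most $C/\de_{n-1}\le\de^{-1/4}$ outside $I$.

Apply \eqref{energy} to $W^\sharp_{tt}$ on $\Omega$. The boundary term has the good sign, and the integrals over $I$ are bounded by \eqref{HI}. By Gr\"onwall's inequality and \eqref{neg}, $H\ls1+\ell_\sharp H$. Hence $H\ls1$. Likewise $\|W_{tt}\|_{L^2(\R)}\ls1$.

Next apply \eqref{energy} to $D$ on $\R$, using \eqref{DI} on $I$. The change from $m_n$ to $m_{n+1}$ adds to \eqref{diff} a bounded source supported in $I_\sharp$. We obtain
\begin{equation}\label{DL2}
\|D\|_{L^2(\R)}\ls\ell_\sharp^{1/2}.
\end{equation}
For $t\ge2d_\sharp$, interpolation in time gives $\|D_t\|_{L^2(\Omega)}\ls\ell_\sharp^{1/4}$. The equations give $\|D_x\|_{L^2(\Omega)}+\|D_{tx}\|_{L^2(\Omega)}\ls1$. By Sobolev's inequality,
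\[
|D|+|D_t|\ls\ell_\sharp^{1/8}\quad\text{on }\Omega,
\]
which improves \eqref{boot}.

If \eqref{alpha} holds up to $t=T$, the same estimates continue on $[T,1]$. Indeed, by \eqref{late}, the interval $I$ then needs no separate treatment. In that case $W^\sharp$ satisfies \eqref{lip} and \eqref{left}. Also $|D|\ls\ell_\sharp^{1/3}$ everywhere, by \eqref{DL2} and the Lipschitz bounds for $t\ge t_1$, and by Lemma \ref{bomb} for $t\le t_1$. So we may take $W_{n+1}=W^\sharp$.

It remains to find such a seed. Let $\mathcal Z_\pm\subset\mathcal Z$ be the set of seeds for which $|\alpha|$ first reaches $\ell_\sharp$ before the time $T$, with $\alpha=\pm\ell_\sharp$. By \eqref{d2} this crossing is transversal, so the two sets are open and disjoint. If both are non-empty, they cannot cover the interval $\mathcal Z$, and the proof is finished.

\smallskip
\noindent{\it Step 3. An equation for the unstable coordinate.} Let $\Psi$ be the adjoint solution of Lemma \ref{adj} for the $n$-th resonator, with terminal time $T$, multiplied by $e^{d/\de}$. It is supported in the cone $\dist(x,I)\le1.01(T-t)$. This cone meets $x=x_0$ only for $t\le0.7d$, and it does not meet the waves of the larger resonators. On the part of the cone with $x\ge x_0$, \eqref{energy} and \eqref{DI} give
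\begin{equation}\label{cone}
\|D(t)\|_{L^2}\ls|\alpha(t)|+\ell_\sharp^2 .
\end{equation}

Let $b=b(h)$ and $Y=((r^\sharp-r)/b,\ u^\sharp-u)=D+O(|D|^2)$. By the conservative form of \eqref{E2}, $Y$ solves the linearized equation on $x>x_0$, with a source $(0,b\,\partial_xO(|D|^2))$. Set
\[
X(t)=\frac1\ell\int_{x_0}^\infty b\,(mY_h\Psi_h-Y_u\Psi_u)\,dx,\qquad \psi(t)=\frac1\ell\Psi_h(t,x_0).
\]
By Lemma \ref{adj}, outside $I$ the integrand involves only the incoming component of $Y$, which is $\cO_\sharp(\ell_\sharp^2)+O(|D|^2)$. So \eqref{adj1}, \eqref{DI} and \eqref{cone} give
\begin{equation}\label{Xa}
e^{(t-d)/\de}X(t)=(1+o(1))\alpha(t)+\cO_\sharp(\ell_\sharp^2).
\end{equation}
Integrating by parts as in \eqref{dual}, we get
\begin{equation}\label{Xdot}
\dot X=\psi\cdot\big(f_0+O(f_0^2)\big)+\frac1\ell\int_{x_0}^\infty O\big(|\partial_x(b\Psi)|\,|D|^2\big)dx .
\end{equation}

First let $t\le d-\de$. At the points reached by waves from $I_\sharp$ we have $t+\dist(x,I)\ge d-\de$, so $|\partial_x(b\Psi)|\ls1$ there. At the other points of the cone, including all of $I$, $D$ is the difference estimated in \eqref{seed}. By \eqref{neg} and \eqref{cone}, $\alpha$, $X(0)$ and the last term in \eqref{Xdot} are all $\cO_\sharp(\ell_\sharp^4)$. Hence
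\[
X(d-\de)=\mathsf k+\cO_\sharp(\ell_\sharp^4),\qquad \mathsf k:=\int\psi f_0\,dt .
\]
For $t\ge d-\de$ we have $\psi=0$. By \eqref{cone}, \eqref{Xa} and \eqref{alpha},
\[
|\dot X|\ls e^{-(t-d)/\de}(\alpha^2+\ell_\sharp^4)\ls\ell_\sharp|X|+\ell_\sharp^4 .
\]
So, as long as \eqref{alpha} holds,
\begin{equation}\label{Xk}
X(t)=(1+o(1))\mathsf k+\cO_\sharp(\ell_\sharp^4).
\end{equation}

\smallskip
\noindent{\it Step 4. Both signs occur.} The function $\psi$ does not depend on the seed in $\mathcal Z$, and $\|\psi\|_{C^3}\le\e^{-C}$. By Lemma \ref{emit} and \eqref{neg},
\[
\mathsf k=-\tfrac g4\ell_\sharp E_\sharp\big(\psi(T_\sharp)+o(1)\big).
\]
By \eqref{adj2}, for $t\le2d_\sharp=2\de$ we have
\[
\psi(t)=e^{-t/\de}\big(\Rea(\tilde ce^{-i\omega t/\ell})+o(|\tilde c|)\big),\qquad |\tilde c|\gtrsim\e^{-1/2}.
\]
The interval $J_{n+1}$ has length at least $\de^3$, so it contains many periods. It therefore contains release times with $\psi(T_\sharp)\ge1$ and release times with $\psi(T_\sharp)\le-1$. For these, $|\mathsf k|\ge\ell_\sharp^3$, and $\mathsf k$ takes both signs.

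For such seeds, \eqref{Xk}, \eqref{Xa} and \eqref{neg} show that \eqref{alpha} cannot hold up to $T$. At the first time when $|\alpha|=\ell_\sharp$, they also show that $\alpha$ has the sign of $\mathsf k$. Hence $\mathcal Z_+$ and $\mathcal Z_-$ are both non-empty. \hfill$\Box$

\section{Estimates for the viscous problem}

\subsection{The seed produced by heat conduction}
We return for a moment to the variables of Section 3. Let $\overline\Psi$ be the adjoint solution for $\overline W=(\bar h,\bar u)$ with terminal time $1/\ell$. Evaluate the terms $\cF,\cG$ of \eqref{NS2} on $(\overline W,m)$, and set
\[
\Gamma(t_0)=\int_{t_0}^{1/\ell}\Big\langle\cF(t)+\Big(\frac{\bar u_x(t)}{m^2}\int_{t_0}^t\cG,\ 0\Big),\ \overline\Psi(t)\Big\rangle\,dt .
\]
This is the first-order effect on the unstable coordinate of a dissipation that starts at the time $t_0$.

\begin{lemma}\label{phase}
There is $t_0\in[0,7]$ such that $|\Gamma(t_0)|\ge\de^3$.
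\end{lemma}

\noindent{\bf Proof.} We have
\[
\Gamma'(t_0)=-\langle\cF,\overline\Psi\rangle(t_0)-\int\cG(t_0)\,\mathsf H(t_0)\,dx,\qquad \mathsf H(t_0)=\int_{t_0}^{1/\ell}\frac{\bar u_x\overline\Psi_h}m\,dt .
\]
Here $\mathsf H=\cO(1)$ and $\partial_{t_0}\mathsf H=\cO(\e)$. For $t\le7$, the functions $\cF$ and $\cG$ are supported in $I$, their time derivatives are $\cO(\e)$, and
\[
\cF=\cF_0+\cO(\e),\qquad \cF_0=\Big(\frac{\kappa(\log m)_{xx}}{\gamma c_vm},\ 0\Big).
\]
Since $\overline\Psi_t=-\A\overline\Psi+\cO(\e)$, it follows from \eqref{adj1} that
\[
\Gamma''(t_0)=\langle\A\cF_0,\overline\Psi(t_0)\rangle+\cO(\e)=\Rea\Big(\frac{i}{\mathsf n_1}e^{-i\omega t_0-i\pi/4}\langle\cF_0,e_1\rangle\Big)+\cO(\e^{1/2}).
\]
By \eqref{heat}, this sinusoid has amplitude at least $c\de^2$. So $\Gamma''\ge c\de^2/2$ on a subinterval of length one, and $|\Gamma|\ge c\de^2/32$ somewhere on that subinterval. \hfill$\Box$

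\medskip
From now on every resonator is defined with this value of $t_0$.

\subsection{The choice of the viscosity}

\begin{lemma}\label{approx}
Fix an integer $K$, and let $N$ be large. In Theorem \ref{chain}, take $J_N=[d_N^3,2d_N^3]$, and prescribe for $\zeta_N$ the sign of $\Gamma(t_0)$. Let $U_N$ be the resulting Euler solution. Then there are $\nu>0$ with
\begin{equation}\label{nu}
\log(1/\nu)=(1+o(1))\,T_N/\de_N
\end{equation}
and a smooth function $\bar U$ on $[0,1]\times\R$, equal to $U_*$ for $|x|\ge3$, with the following properties. It solves \eqref{NS} up to $O(\nu^K)$. Its datum consists of the first $N$ resonators with all seeds zero. Finally,
\begin{equation}\label{app}
\|\bar U-U_N\|_{C^2}\le\nu^{1/2},\qquad\|\bar U\|_{C^2}\le\nu^{-1/4},\qquad\int_0^1\|\bar u_x\|_{L^\infty}dt\le4C_0\log\frac1\nu .
\end{equation}
\end{lemma}

\noindent{\bf Proof.} We use the variables of the $N$-th resonator and drop the index $N$. In these variables the viscosity is $\hat\nu=\nu/\ell$, and $\e t_*=T_N/\de\ge\de^{-1/2}$. We look for $\bar U$ in the form
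\[
(W,m)+\sum_{k=1}^K\hat\nu^k(Y^{(k)},m^{(k)}),\qquad Y^{(k)}(0)=\zeta^{(k)}\mathbf e,\quad m^{(k)}(0)=0 .
\]
Expanding \eqref{NS2} in powers of $\hat\nu$ gives
\begin{equation}\label{corr}
\partial_tm^{(k)}=\cG^{(k)},\qquad b\,\partial_tY^{(k)}=\A Y^{(k)}+BY^{(k)}+\cF^{(k)}+\Big(\frac{u_x}{m^2}m^{(k)},0\Big).
\end{equation}
Here $b$ and $B$ are the coefficients of the linearization at $W$. The terms $\cF^{(1)},\cG^{(1)}$ are $\cF,\cG$ evaluated on $U_N$. For $k\ge2$, they are polynomials in the earlier correctors and their derivatives.

\smallskip
\noindent{\it Step 1. Bounds on the correctors.} We claim that the $\zeta^{(k)}$ can be chosen so that the correctors, with any fixed number of derivatives, are bounded by $\e^{-C}$ for $t\le t_*$. On this time interval the resonators do not interact. For the first $N-1$ of them the claim follows from \eqref{energy}, since there $\int_0^{t_*}\|W_t\|_{L^\infty}dt\le1$.

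For the last resonator we use induction on $k$. The function $m^{(k)}$ is obtained by integration. Outside $I$, the incoming component of $Y^{(k)}$ solves a transport equation with a known source, because $BY$ has no incoming component there. So the incoming data on $I$ are bounded by $\e^{-C}$, and they do not depend on $\zeta^{(k)}$. By \eqref{d3}, there is $|\zeta^{(k)}|\le\e^{-C}$ for which $\alpha(t_*)=0$. Then \eqref{d1} bounds $Y^{(k)}$ on $I$. Its time derivatives are bounded by \eqref{key2}, with the projections estimated as in \eqref{proj}. The outgoing components are then obtained by transport. This proves the claim.

After the time $t_*$, we use only \eqref{energy}, \eqref{lin} and \eqref{late}. It follows that $U_N$ and the correctors, with any fixed number of derivatives, are bounded on the whole time interval by
\begin{equation}\label{sub}
\exp(C\de^{-1/4}).
\end{equation}

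\smallskip
\noindent{\it Step 2. The first corrector.} By \eqref{seed} and interpolation, $W^{\zeta_N}-W^0$ and its derivatives are at most $\e^{-C}e^{-\e t_*/4}$ on $[0,t_*/2]$. Up to errors of this size, $Y^{(1)}$ solves there the system \eqref{corr} formed with $W^0=\overline W(\cdot+t_0)$. We pair it with $\overline\Psi(\cdot+t_0)$, which decays like $e^{-\e t}$. By \eqref{dual} and \eqref{adj1},
\[
(1+o(1))\,\zeta^{(1)}=-\Gamma(t_0)+O(\e^{-C}e^{-\e t_*/4}).
\]
By Lemma \ref{phase}, $|\zeta^{(1)}|\ge\de^3/2$, and the sign of $\zeta^{(1)}$ is opposite to that of $\zeta_N$.

\smallskip
\noindent{\it Step 3. Cancelling the seed.} By \eqref{seed}, $\zeta_N$ is smaller than any fixed power of $\e$. Hence the equation
\[
\zeta_N+\sum_{k=1}^K\hat\nu^k\zeta^{(k)}=0
\]
has a positive root $\hat\nu=(1+o(1))|\zeta_N/\zeta^{(1)}|$. With this choice the total seed vanishes, and \eqref{nu} follows from \eqref{seed}. The bound \eqref{sub} is $\nu^{-o(1)}$, so the residual is at most $\nu^{K+1-o(1)}$. The estimates \eqref{app} follow from \eqref{sub}, \eqref{lip} and \eqref{nu}. \hfill$\Box$

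\subsection{Relative entropy estimate}

\begin{lemma}\label{stab}
Let $\bar U$ be smooth on $[0,T]\times\R$ with $T\le1$, equal to a constant outside a fixed compact set, and with values in a fixed compact subset of $\{v,\theta>0\}$. Suppose that it solves \eqref{NS} up to $O(\nu^K)$, and that
\[
\|\bar U\|_{C^2}\le\nu^{-1/4},\qquad\int_0^T\|\bar u_x\|_{L^\infty}dt\le C_1\log(1/\nu).
\]
Let $U$ be the smooth solution of \eqref{NS} with a smooth datum such that $U(0)-\bar U(0)$ is $O(\nu^K)$ and supported in a fixed compact set. If $K$ is large in terms of $C_1$ and these sets, and $\nu$ is small, then
\[
\mathcal E(t):=\int_\R\eta(U|\bar U)\,dx\le\nu^K\qquad(0\le t\le T).
\]
\end{lemma}

\noindent{\bf Proof.} Put $\mathsf v=v/\bar v$, $\mathsf z=\theta/\bar\theta$ and $\varpi=\log\mathsf z$. We work on the maximal time interval on which $1/2\le\mathsf v\le2$. Using the energy and entropy balances for $U$ and the Gibbs relation for $\bar U$, one finds
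\[
\frac{d\mathcal E}{dt}=\int\Big\{-\bar p\,\bar u_x\big(\Phi(\mathsf z/\mathsf v)+\gamma\Phi(\mathsf v)\big)+(\gamma-1)\bar\theta\bar S_t\Phi(\mathsf v)+\mathcal V+\mathcal H\Big\}dx+O(\mathcal E+\nu^{2K}).
\]
The last term comes from the residuals, and
\begin{align*}
\mathcal V&=\frac{\nu\mu}{\bar v}\Big(\big(1+\tfrac1{\mathsf v}\big)\bar u_xu_x-\frac{u_x^2}{\mathsf z\mathsf v}-\bar u_x^2(1+\varpi)\Big),\\
\mathcal H&=-\nu\kappa\frac{\bar\theta\varpi_x^2}v-\nu\kappa\bar\theta_x\Big(\frac1v-\frac1{\bar v}\Big)\varpi_x .
\end{align*}
Maximizing in $u_x$ gives
\[
\mathcal V\le\frac{\nu\mu\bar u_x^2}{\bar v}\Big(\Phi(\mathsf z)+\frac{\mathsf z(\mathsf v-1)^2}{4\mathsf v}\Big)\le C\eta .
\]
Also $\mathcal H\le-c\nu\varpi_x^2+C\eta$, $\Phi(\mathsf z/\mathsf v)\le C\eta$ and $|\bar S_t|\le1$. Therefore
\[
\frac{d\mathcal E}{dt}+c\nu\|\varpi_x\|_{L^2}^2\le C(1+\|\bar u_x\|_{L^\infty})\mathcal E+C\nu^{2K}.
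\]
Note that the large gradient $\bar\theta_x$ does not enter the growth rate. For $K\ge CC_1+10$, Gr\"onwall's inequality gives
\begin{equation}\label{gron}
\sup_t\mathcal E+\nu\int\|\varpi_x\|_{L^2}^2dt\le\nu^K .
\end{equation}

It remains to improve the bounds on $\mathsf v$. Every unit interval contains a point where $|\sqrt{\mathsf z}-1|\le C\mathcal E^{1/2}$, and the integral of $\mathsf z$ over it is bounded. Hence $\|\sqrt{\mathsf z}-1\|_{L^\infty}\le C(\mathcal E^{1/2}+\|\varpi_x\|_{L^2})$. By \eqref{gron},
\[
\int\|\mathsf z-1\|_{L^\infty}dt\le C\nu^{(K-1)/2}.
\]
Let $\lambda=\log\mathsf v$, $k_0=\frac12e^{-|x|}$ and $k_1=\operatorname{sgn}(x)k_0$. Convolve the difference of the momentum equations with $k_1$, and use $(\log v)_t=u_x/v$. This gives
\[
\partial_t\big(\nu\mu(\lambda-k_0*\lambda)-k_1*(u-\bar u)\big)=p-\bar p-k_0*(p-\bar p)+O(\nu^K).
\]
The three convolutions are $O(\mathcal E^{1/2})$. Moreover
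\[
\operatorname{sgn}(\lambda)(p-\bar p)=\operatorname{sgn}(\lambda)\,\bar p\,(\mathsf ze^{-\lambda}-1)\le C|\mathsf z-1| .
\]
For fixed $x$, integrate from the last zero of $\lambda(\cdot,x)$, or from $t=0$ if there is none. We obtain $|\lambda|\le C\nu^{(K-3)/2}$. So the bounds on $\mathsf v$, and with them \eqref{gron}, hold on all of $[0,T]$. \hfill$\Box$

\section{Proof of the main theorem}

\subsection{The datum}
Let $U_0$ consist of all the resonators, with all seeds equal to zero, and let $m_\infty=\lim m_n$. Then $U_0-U_*$ is supported in $[0,2\de_0]$ and is smooth away from the origin.

On $I_n$, the acoustic part has size $O(\e_n)$ and gradient $O(1/\de_n)$, so its variation is at most $\de_n$. The entropy part satisfies \eqref{msize} at the scale $\ell_n\ge\de_n^{3P}$. Take $\mathsf a=1/(6P)$. The $n$-th resonator then has $C^{\mathsf a}$ norm at most $\de_n^{1/3}$, and $\mathsf p$-variation at most
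\[
C\big(L_n(\de_nL_n^2)^{\mathsf p-1}\big)^{1/\mathsf p}.
\]
Both series converge, and their sums tend to zero with $\de_0$. This proves part 1) of Theorem \ref{main}.

\subsection{The limit points}
Given $\iota\in\{0,1\}^{\mathbb N}$, let $J_n=[1.2d_n,1.3d_n]$ if $\iota_n=0$, and $J_n=[1.5d_n,1.6d_n]$ if $\iota_n=1$. Take all the signs positive. Theorem \ref{chain} gives a sequence $W_n^\iota$. By its part 2), the sequence converges in $C^{1/2}([0,1]\times\R)$ to a function $W^\iota$ that is locally Lipschitz for $t>0$.

Let $U^\iota$ correspond to $(W^\iota,m_\infty)$. It is a uniform limit of smooth solutions, so it is a weak solution of \eqref{E} with $S_t=0$. Its datum is $U_0$, since $\zeta_n\to0$.

At the time $1.4d_n$, the supremum of $|W_n^\iota|$ over $I_n$ is $o(\e_n)$ if $\iota_n=0$, and at least $c\e_n$ if $\iota_n=1$. Since $|W^\iota-W_n^\iota|\le2\ell_{n+1}^{1/4}=o(\e_n)$, the function $U^\iota(1.4d_n,\cdot)$ determines $\iota_n$. So the restriction of $U^\iota$ to $[0,T]\times\R$ determines all but finitely many digits of $\iota$. This proves part 3).

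\subsection{Proof of \eqref{conv}}
Fix $\iota$, and take $K$ as in Lemma \ref{stab} with $C_1=4C_0$. For large $N$, keep the first $N-1$ prescriptions made above, and make the $N$-th as in Lemma \ref{approx}. That lemma gives a viscosity $\nu_N$ and an approximate solution $\bar U_N$. By \eqref{nu} and \eqref{scales2}, $\nu_N\to0$. By \eqref{app} and Theorem \ref{chain}, $\bar U_N\to U^\iota$ uniformly.

The difference $U_0-\bar U_N(0)$ consists of the resonators with $n>N$. By \eqref{scales} and \eqref{nu}, for large $N$,
\[
\|U_0-\bar U_N(0)\|_{L^\infty}\le\de_{N+1}^{1/2}=\exp\Big(-\frac{\de_{N-1}^2}{2\de_N}\Big)\le\exp\Big(-\frac{3K\de_{N-1}^3}{\de_N}\Big)\le\nu_N^K .
\]
So Lemma \ref{stab} applies to every smooth datum that lies within $\nu_N^K$ of $U_0$ and equals $U_*$ for $|x|\ge2$. By Fatou's lemma, its conclusion also holds, for almost every $t$, for the solution with datum $U_0$. Finally,
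\[
\eta(U^{\nu_N}|U^\iota)\le C\eta(U^{\nu_N}|\bar U_N)+C|\bar U_N-U^\iota|^2,
\]
and \eqref{conv} follows. This completes the proof of Theorem \ref{main}. \hfill$\Box$

\subsection{Proof of Corollary \ref{cor}}
Convergence in relative entropy implies convergence in $L^1_{\rm loc}$. So the first claim follows from parts 2) and 3) of the theorem.

For the second claim, approximate the given datum uniformly by a smooth datum $\hat U_0$ that is constant on some interval $(-2l,2l)$. After a scaling and a Galilean transformation, we may assume that this constant is $U_*$. For a short time $T\le l/4$, the Euler solution $\hat U$ with datum $\hat U_0$ is smooth and equals $U_*$ on $(-l,l)$. Its correctors \eqref{corr}, taken with zero data, are bounded independently of $\nu$ and vanish on $(-l,l)$.

Choose $U_0$ with $\epsilon_0\le l/4$ as small as we please. For $t\le T$, the functions $\bar U_N-U_*$ are supported in $(-l,l)$. Adding them to the corrected $\hat U$ gives approximate solutions to which Lemma \ref{stab} applies, after increasing $K$ if necessary. Hence the solutions of \eqref{NS} with datum $\hat U_0+U_0-U_*$ have every $\hat U+U^\iota-U_*$ as a limit point on $[0,T]$. By part 3) of the theorem, they do not converge on any time interval starting at $0$. \hfill$\Box$

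\end{document}
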